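\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fix}{\textsc{Fix}}
\newcommand{\col}{\textsc{Col}}
\newcommand{\cox}{\textsc{Cox}}
\newcommand{\art}{\textsc{Art}}
\newcommand{\gar}{\textsc{Gar}}
\newcommand{\wt}{\widetilde}
\newcommand{\join}{\vee}
\newcommand{\meet}{\wedge}
\newcommand{\gen}[1]{\langle #1\rangle}
\renewcommand{\thepart}{\Roman{part}}

\begin{document}

\title{Euclidean Artin groups are semihyperbolic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove that every Artin group of euclidean type is semihyperbolic
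  and satisfies the Farrell--Jones conjecture.  In particular, these
  groups have a solvable conjugacy problem and satisfy a quadratic
  isoperimetric inequality.  The proofs take place in the
  crystallographic Garside groups of McCammond and Sulway, whose normal
  forms use an infinite alphabet.  We measure what these normal forms
  hide by an analogue of annular subsurface projection, and we show
  that each of these groups is an extension of a finite-type Garside
  group by a free group.
\end{abstract}
\maketitle

\tableofcontents

An Artin group of spherical type has a Garside structure with finitely
many simple elements.  This one fact solves its word and conjugacy
problems and gives it the large-scale geometry of a nonpositively
curved space.

For the Artin groups of euclidean type, McCammond and Sulway
\cite{MS17} found a substitute.  They embedded each irreducible group
$\art(\wt X_n)$ in a group $\gar(\wt X_n,w)$ that has a Garside
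structure with infinitely many simple elements.  They deduced that
$\art(\wt X_n)$ is torsion-free and centerless, that its word problem
is solvable and that it has a finite-dimensional classifying space.
The other classical consequences of a Garside structure do not follow
in the same way.  The usual conjugacy algorithm becomes a search
through an infinite set, and a normal form with a single letter can
represent an element of arbitrarily large word length.

In this article we recover many of the missing consequences, by an
argument that is the same for all euclidean types.  There are four
main results.  The first concerns the word metric of the Garside group
with respect to a \emph{finite} generating set.  Semihyperbolicity is
the coarse form of nonpositive curvature introduced by Alonso and
Bridson \cite{AB95}; see Definition~\ref{def:semi}.

\begin{main}[Semihyperbolic Garside groups]\label{main:garside}
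  For every irreducible euclidean Coxeter group $\cox(\wt X_n)$ with
  $n\geq 2$ and every Coxeter element $w$, the group $\gar(\wt X_n,w)$
  is finitely generated and semihyperbolic.
\end{main}

The second transfers this property to the Artin group.

\begin{main}[Semihyperbolic Artin groups]\label{main:semi}
  Every irreducible euclidean Artin group $\art(\wt X_n)$ is
  semihyperbolic.  For $n\geq2$ it is undistorted in
  $\gar(\wt X_n,w)$.
\end{main}

The third approximates the infinite Garside structure by finite ones.

\begin{main}[Finite-type quotients]\label{main:quotient}
  Let $G=\gar(\wt X_n,w)$ with $n\geq2$ and let $G_N$ be the largest
  quotient of $G$ in which $w^N$ is central.  For all sufficiently
  divisible $N$, the group $G_N$ is a Garside group of finite type and
  the kernel of $G\to G_N$ is free.  These kernels have trivial
  intersection.
\end{main}

The fourth collects the consequences for the Artin groups.

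\begin{main}[Euclidean Artin groups]\label{main:artin}
  Every irreducible euclidean Artin group has a solvable conjugacy
  problem, satisfies a quadratic isoperimetric inequality, and
  satisfies the Farrell--Jones conjecture in $K$- and $L$-theory with
  coefficients in additive categories.  The centralizer of each finite
  subset is finitely presented, its finitely generated abelian
  subgroups are undistorted, and its polycyclic subgroups are
  virtually abelian.
\end{main}

Much has been proved since \cite{MS17}.  Paolini and Salvetti
established the $K(\pi,1)$ conjecture in euclidean type \cite{PS21}
and Calvez proved acylindrical hyperbolicity \cite{Cal22}.  Two
preprints of September 2026 prove the $K(\pi,1)$ conjecture
\cite{OAI1} and solve the word problem \cite{OAI3} for all Artin
groups.  Together with \cite{JS23}, they extend the four conclusions
of McCammond and Sulway to every irreducible non-spherical Artin
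group.  We do not use these results.

The properties in Theorems~\ref{main:semi} and~\ref{main:artin} have
so far been approached one type at a time.  In types $\wt A$ and
$\wt C$ the groups are closely related to braid groups, and in type
$\wt B$ to a simplicial arrangement, so that finite-type Garside
theory is available; see \cite{CP03,Fra04,CMS10,HH23}.  Roushon
treated the Farrell--Jones conjecture in these three types
\cite{Rou21}, and \cite{Rou20} states it in type $\wt D$.  We know of
no earlier solution of the conjugacy problem, and no earlier quadratic
isoperimetric inequality, for the family $\wt D_n$ or for $\wt F_4$,
$\wt E_6$, $\wt E_7$ and $\wt E_8$.  Nor do we know an earlier proof
of the Farrell--Jones conjecture for these four exceptional groups.
One expects all of these groups to be biautomatic, which is stronger
than Theorem~\ref{main:semi}.  We have not proved this; see
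Conjecture~\ref{conj:biautomatic}.

Our method is to treat a power of $w$ as if it were a Dehn twist.  The
coordinate built in Section~\ref{sec:annular} imitates the annular
projections of Masur and Minsky \cite{MM00}, and
Proposition~\ref{prop:bgi} is modeled on their bounded geodesic image
theorem.  The way we order these projections and compare each one with
its neighbors follows \cite{Beh06,BBF15}.  Mapping class groups were
shown to be semihyperbolic, by other arguments, in \cite{DMS23,HHP23}.
The quasimorphism of Lemma~\ref{lem:quasi} comes from the
Nielsen--Thurston action of braids on arcs \cite{SW00,Mal05}, and
Lemma~\ref{lem:transport} was suggested by the perpendicular calculus
of Geigle and Lenzing \cite{GL91}.  The quotients in
Theorem~\ref{main:quotient} are analogues of the Garside groups of
type $(e,e,r)$ of Bessis and Corran \cite{BC06}, and their kernels are
analyzed by a Morse argument in the style of Bestvina \cite{Bes99}.

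\medskip\noindent\textbf{Overview:} Part I fixes notation and states
the results of \cite{MS17} that we need.  Part II assigns a height to
each of the infinitely many simple elements and turns these heights
into a twisting coordinate on the whole group.  Part III proves the
four main results in order.

\part{Background}

The first section of this part is about Garside groups in general and
the second is about the crystallographic ones.

\section{Garside structures and bicombings}

We use the term Garside group as in \cite{MS17}, so the set of simple
elements may be infinite.  When it is finite the group has
\emph{finite type}.  The standard facts below can be found in
\cite{DDGKM}.

\begin{defn}[Order and normal forms]
  Let $G$ be a Garside group with Garside element $w$, set of simple
  elements $P$ and positive monoid $G^+$.  Write $x\leq y$ when
  $x^{-1}y\in G^+$.  This makes $G$ a lattice in which $P=[1,w]$.  The
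  order is preserved by all left multiplications and by right
  multiplication by $w$.  In our examples there is a length
  homomorphism $\ell\colon G\to\R$ with discrete image which is
  positive on $G^+\setminus\{1\}$.  The \emph{complement} of $u\in P$
  is $\partial u=u^{-1}w$, and we write $u^w=w^{-1}uw$.  The group is
  presented by the generators $P$ and the relations $u\cdot v=uv$ for
  $u,v,uv\in P$.  Each element has a unique \emph{normal form}
  $w^mu_1\cdots u_r$ whose \emph{letters} $u_i\in P\setminus\{1,w\}$
  satisfy $\partial u_i\meet u_{i+1}=1$.
\end{defn}

\begin{defn}[Tracks]\label{def:track}
  For $x,y\in G$ and $t\in\Z$ let $p_t=xw^t\meet y$.  Let
  $w^{t_0}u_1\cdots u_r$ be the normal form of $x^{-1}y$ and put
  $t_1=t_0+r$.  Then $p_t=xw^t$ for $t\leq t_0$, $p_t=y$ for
  $t\geq t_1$, and $p_t=xw^{t_0}u_1\cdots u_{t-t_0}$ in between.  We
  call $p_{t_0},\ldots,p_{t_1}$ the \emph{track} from $x$ to $y$ and
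  we call $t$ the \emph{time}.  The number $\delta(x,y)=r$ is the
  least value of $i'-i$ such that $xw^i\leq y\leq xw^{i'}$.  It is a
  left-invariant pseudometric that depends only on the cosets
  $x\gen w$ and $y\gen w$.  The formula for $p_t$ shows the following.
  \begin{enumerate}
  \item For $t_0\leq s\leq t\leq t_1$, the track from $p_s$ to $p_t$
    is $p_s,\ldots,p_t$.
  \item The sequence of cosets $p_t\gen w$ depends only on $x\gen w$
    and $y\gen w$, and it is reversed when $x$ and $y$ are exchanged.
  \item If $xw^{-1}\leq x'\leq xw$ and $yw^{-1}\leq y'\leq yw$, then
    $p_tw^{-1}\leq p'_t\leq p_tw$ for all $t$, and $t_0$ and $t_1$
    change by at most $2$.
  \end{enumerate}
\end{defn}

\begin{defn}[Semihyperbolic groups]\label{def:semi}
  A finitely generated group with word metric $d$ is
  \emph{semihyperbolic} when one can choose, for each pair $x,y$, a
  sequence $\gamma_{x,y}(0),\gamma_{x,y}(1),\ldots$ that starts at $x$
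  and is eventually constant at $y$, with the following properties.
  Up to the time at which it stops, each sequence is a quasigeodesic
  with uniform constants.  The choice is equivariant:
  $\gamma_{gx,gy}=g\gamma_{x,y}$.  And there is a constant $C$ such
  that for all $m$
  \[d(\gamma_{x,y}(m),\gamma_{x',y'}(m))\leq C(d(x,x')+d(y,y')).\]
  It is enough to check the last condition when $d(x,x')\leq1$ and
  $d(y,y')\leq1$.
\end{defn}

The next result is from \cite{AB95}; see also
\cite[III.$\Gamma$.4]{BH99}.

\begin{thm}[Consequences]\label{thm:consequences}
  A semihyperbolic group is finitely presented, satisfies a quadratic
  isoperimetric inequality and has a solvable conjugacy problem.
  Centralizers of finite subsets are finitely generated and
  semihyperbolic, finitely generated abelian subgroups are
  undistorted, and polycyclic subgroups are virtually abelian.
\end{thm}

\section{Crystallographic Garside groups}

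The group $\art(\wt A_1)$ is free, so Theorems~\ref{main:semi}
and~\ref{main:artin} hold for it.  From now on $n\geq2$.  We fix
$W=\cox(\wt X_n)$ acting on the euclidean space $E$ and a Coxeter
element $w$, and we write $A=\art(\wt X_n)$ and $G=\gar(\wt X_n,w)$.
The symbol $O(1)$ denotes a quantity bounded in terms of $W$ and $w$
alone.

The isometry $w$ translates a unique line, whose direction is called
\emph{vertical}.  A reflection is \emph{horizontal} if its hyperplane
is parallel to this line and \emph{vertical} otherwise.  An isometry
is \emph{elliptic} if it fixes a point.  We use the following summary
of \cite[Sections 5--10]{MS17}.

\begin{thm}[McCammond--Sulway]\label{thm:ms}
  The group $G$ is a Garside group.  Its simple elements can be
  identified with isometries of $E$, and left and right divisibility
  define the same order on $P$.  There is a partition $P=P_0\sqcup M$
  with the following properties.
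  \begin{enumerate}
  \item $P$ contains the interval $[1,w]^W$ of $W$ with respect to
    reflection length.  This interval has three rows.  The \emph{bottom
    row} consists of its elliptic elements that move every point
    horizontally, the \emph{top row} of their complements, and the
    \emph{middle row} $M$ of the elements $u$ for which $u$ and
    $\partial u$ are both elliptic.  Every chain in $P$ that meets $M$
    lies in $[1,w]^W$.
  \item An elliptic element $u$ of $[1,w]^W$ is a product of
    reflections that divide it, and its divisors fix $\fix(u)$
    pointwise.
  \item $P_0$ is a finite sublattice of $P$ closed under complements.
    It is the set of simple elements of a subgroup
    $F=F_1\times\cdots\times F_k$, where $F_j\cong\art(B_{n_j})$,
    $n_j\geq2$, has its dual Garside structure with Garside element
    $w_j$, and $w=w_1\cdots w_k$.  The monoid $F^+$ is generated by the
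    horizontal reflections in $P$ and by certain \emph{factored
    translations}.
  \item The subgroup generated by $[1,w]^W$ is isomorphic to $A$, and
    $G=A*_DF$, where $D$ is generated by $w$ and the horizontal
    reflections in $P$.
  \end{enumerate}
\end{thm}

By (1) and (2), an element of $P_0$ below an element of $M$ is in the
bottom row, an element of $P_0$ above an element of $M$ is in the top
row, and no element of the bottom row has a divisor in $M$.

We also need the explicit description of $F$ from \cite[Sections 3, 4
and 7]{MS17}, which we rewrite with periodic indices.

\begin{defn}[Coordinates]\label{def:coordinates}
  The quotient of $E$ by the vertical direction is an orthogonal
  product $E_1\times\cdots\times E_k$.  A point of $E_j$ is a real
  sequence $(x_i)_{i\in\Z}$ with $x_{i+n_j}=x_i-1$, taken modulo
  constant sequences.  Vectors are $n_j$-periodic sequences modulo
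  constants.  On representatives with mean zero the inner product is
  $\lambda_j\sum_{i=1}^{n_j}v_iv_i'$ for some $\lambda_j>0$.  The
  Coxeter element acts by $(wx)_i=x_{i-1}$, and the horizontal
  hyperplanes of $W$ are the hyperplanes $x_a=x_b$ with
  $a\not\equiv b \pmod{n_j}$.  The \emph{gaps} $g_i(x)=x_{i-1}-x_i$ are
  periodic in $i$ and sum to $1$ over a period.  The \emph{column}
  $\col\subset E$ is the set where all gaps in all factors are
  nonnegative.  It is a product of simplices and a vertical line.

  Let $\eta\colon E\to\R$ be an affine function that is constant in
  horizontal directions and satisfies $\eta(w^{-1}x)=\eta(x)+1$, and
  let $\xi$ be the vertical vector that increases $\eta$ by $1$.
\end{defn}

\begin{defn}[Chords]\label{def:chords}
  The horizontal reflections in $P\cap F_j$ are the reflections
  $s_{ab}$ in the hyperplanes $x_a=x_b$ with $a<b<a+n_j$.  We call them
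  \emph{chords}; the pair $(a,b)$ is defined up to a shift by $n_j$.
  They have the following properties.
  \begin{enumerate}
  \item $F_j=H_j\rtimes\gen{w_j}$, where $H_j$ is generated by the
    chords and is the Artin group of type $\wt A_{n_j-1}$ on the
    generators $s_{a,a+1}$.  We have
    $w_j^{-1}s_{ab}w_j=s_{a-1,b-1}$, so $w_j^{n_j}$ is central in $F$.
  \item $s_{ab}s_{bc}=s_{bc}s_{ac}$ when $a<b<c<a+n_j$.
  \item If a chord $s_{a'b'}$ in $F_j$ divides $\partial s_{ab}$, then
    either $a\leq a'<b'\leq b-1$ after a shift, or neither $a'$ nor
    $b'$ is congruent modulo $n_j$ to any of $a,\ldots,b-1$.
  \end{enumerate}
  Item (3) is read off from the type $B$ noncrossing partition of
  $\Z/2n_j\Z$ that corresponds to $\partial s_{ab}$.  Its blocks are
  $\{a,\ldots,b-1\}$, the antipode of this set, and the rest.

  The \emph{winding number} $\omega_j\colon F\to\Z$ sends $w_j$ to $1$
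  and kills $H_j$ and the other factors.  It takes only the values $0$
  and $1$ on $P_0$.  By (1), $D$ is the subgroup where
  $\omega_1=\cdots=\omega_k$.
\end{defn}

We call a left coset of $F$ in $G$ a \emph{sheet}.

\begin{lem}[Sheets]\label{lem:sheets}
  The order on $G$ restricts to the order on $F$, and $F$ is closed
  under meets and joins in $G$.  The times at which a track lies in a
  given sheet form an interval.  Every $y\in G$ has a greatest element
  $\pi(y)$ of $F$ below it.
\end{lem}

\begin{proof}
  Since $P_0$ is a sublattice closed under complements, normal forms in
  $F$ are normal forms in $G$.  So the orders agree and $F\cap P=P_0$.
  Suppose that $f,f'\in F$ have meet $1$ in $F$.  Then $w\meet f$ and
  $w\meet f'$ lie in $P_0$ and have trivial meet in $P_0$, hence in
  $P$, and so $f\meet f'=1$ in $G$.  By translation, $F$ is closed
  under meets.  The same argument applies to the order defined by right
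  divisibility, and inversion turns meets in that order into joins.

  If $p_s$ and $p_t$ lie in a sheet, then so does
  $p_{s+i}=p_sw^i\meet p_t$ for $0\leq i\leq t-s$.  Finally, the set of
  elements of $F$ below $y$ is nonempty and closed under joins, so an
  element of largest length in it is its greatest element.
\end{proof}

The map $\pi$ preserves order and meets, and
$\pi(fyw^i)=f\pi(y)w^i$ for $f\in F$.

\part{Twisting}

In this part we measure how a track winds around a sheet.

\section{Heights and transport}

We first assign heights to the elements of $M$ and then compute how
heights change when these elements are pushed past chords.  The first
lemma is a form of the results on axial vertices in
\cite{McC15,PS21}, and we include its short proof.

\begin{lem}[Vertices]\label{lem:vertices}
  For each vertical reflection $r$, the isometry $wr$ fixes a point
  $v_r\in\col$.  Every element of $M$ fixes a point of $\col$, and $M$
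  has finitely many orbits under conjugation by $w$.
\end{lem}

\begin{proof}
  Write $w=s_0\cdots s_n$, where the $s_i$ are the reflections in the
  walls of a chamber $\sigma$, and read subscripts modulo $n+1$.
  Define $y_m\in W$ for $m\in\Z$ by $y_0=1$ and $y_{m+1}=y_ms_m$.  The
  chambers $\sigma_m=y_m\sigma$ form a gallery with
  $w\sigma_m=\sigma_{m+n+1}$.  The reflection between $\sigma_m$ and
  $\sigma_{m+1}$ is $r_m=y_ms_my_m^{-1}$, and
  $r_mw=y_m(s_{m+1}\cdots s_{m+n})y_m^{-1}$ fixes a vertex of
  $\sigma_m$.  Hence $r_m$ is vertical, since otherwise $r_mw$ would
  lower $\eta$ by $1$ everywhere.

  So the gallery lies in a single chamber of the arrangement of
  horizontal hyperplanes.  This chamber is $w$-invariant.  The only
  fixed point of $w$ in $\prod E_j$ is the point with equal gaps, so
  the chamber is $\col$.  Since $\eta$ tends to $-\infty$ and $+\infty$
  along the two ends of the gallery, every vertical reflection is some
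  $r_m$.  And $wr_m=w(r_mw)w^{-1}$ fixes a vertex of $\sigma_{m+n+1}$.

  If $u\in M$, then $\partial u$ has a vertical reflection $r$ as a
  right divisor.  Thus $u$ divides the elliptic element $wr^{-1}$ and
  fixes $v_r$.  The points $v_r$ lie in finitely many $\gen w$-orbits
  and have finite stabilizers in $W$.
\end{proof}

\begin{defn}[Heights]\label{def:height}
  For $u\in M$ let $Z(u)=\fix(\partial u)\cap\col$.  This set is
  nonempty by Lemma~\ref{lem:vertices}, and it is compact because it
  lies in the hyperplane of a vertical reflection.  The \emph{height}
  $h(u)$ is the maximum of $\eta$ on $Z(u)$.  Since
  $Z(u^w)=w^{-1}Z(u)$, we have $h(u^w)=h(u)+1$, and so only finitely
  many elements of $M$ have height in a given bounded set.  If
  $u\leq v$ in $M$ then $Z(u)\subset Z(v)$.  As there are finitely many
  orbits, there is a constant $B$ such that $\eta$ varies by at most
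  $B$ on each $Z(u)$, and
  \begin{equation}\label{eq:heights}
    |h(u)-h(\partial u)|\leq B,\qquad
    |h(u)-h(v)|\leq B\ \text{ for $u\leq v$ in $M$.}
  \end{equation}
\end{defn}

For a chord $s=s_{ab}$ in $F_j$, let $s_*\colon\Z\to\Z$ send each
$i\in[a,b]+mn_j$ to $b+mn_j$ and fix all other integers.  This map is
nondecreasing and commutes with the shift by $n_j$.  Put
$\kappa_j=-\lambda_j/(n_j|\xi|^2)$.

\begin{lem}[Transport]\label{lem:transport}
  Let $u\in M$, let $s$ be a chord in $F_j$, and suppose that
  $v=u\join s$ lies in $M$.  Then $u'=s^{-1}v$ lies in $M$.  For each
  $x\in Z(u)$ there is a point $x'\in Z(u')$ with the same image as $x$
  in every factor other than $E_j$, whose gaps in $E_j$ satisfy
  \[g_l(x')=\sum_{s_*(i)=l}g_i(x)\quad\text{and}\quad
    \eta(x')-\eta(x)=\kappa_j\sum_{i=1}^{n_j}g_i(x)\,(s_*(i)-i).\]
\end{lem}

\begin{proof}
  The element $u'$ divides $v$, so it is elliptic.  It is not in the
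  bottom row because $v=su'$ is not.  Thus $u'\in M$.

  Let $e_i$ be the vector of $E_j$ given by the indicator function of
  $i+n_j\Z$ and let $d_i=e_i+\kappa_j\xi$.  Adding $d_i$ to a point
  lowers $g_i$ by $1$ and raises $g_{i+1}$ by $1$.  For $y\in E$, the
  vector $w^{-1}y-y$ has vertical component $\xi$, and its component in
  $E_j$ has the mean zero representative $(1/n_j-g_{i+1}(y))_i$.  By
  the choice of $\kappa_j$,
  \begin{equation}\label{eq:pairing}
    \langle d_i,\,w^{-1}y-y\rangle=-\lambda_j\,g_{i+1}(y).
  \end{equation}
  Write $s=s_{ab}$ and define
  \[x'=x+\sum_{i=a}^{b-1}\bigl(g_a(x)+\cdots+g_i(x)\bigr)\,d_i .\]
  This point has the stated gaps and the stated value of $\eta$.  In
  particular $x'\in\col$ and the gaps $g_a,\ldots,g_{b-1}$ vanish at
  $x'$, so $s^w=s_{a-1,b-1}$ fixes $x'$.  Since
  $\partial u'=\partial v\cdot s^w$, it remains to show that
  $\partial v$ fixes $x'$.  We check this for each reflection $r$ that
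  divides $\partial v$.  Such an $r$ fixes $x$, because
  $Z(u)\subset Z(v)$, and it divides $\partial s$.

  Suppose that $r$ is vertical.  Then $s$ divides $wr^{-1}$, so $s$
  fixes $v_r$.  This says that $g_{a+1}+\cdots+g_b$ vanishes at $v_r$,
  and since $v_r\in\col$ each term vanishes.  By \eqref{eq:pairing},
  the vectors $d_a,\ldots,d_{b-1}$ are orthogonal to the nonzero vector
  $w^{-1}v_r-v_r=rv_r-v_r$, which is normal to the hyperplane of $r$.
  So $r$ fixes $x'$.

  Suppose that $r$ is a chord.  If it lies in another factor there is
  nothing to prove.  Otherwise $r=s_{a'b'}$ and
  Definition~\ref{def:chords}(3) leaves two cases.  If
  $a\leq a'<b'\leq b-1$, then $x'_{a'}-x'_{b'}$ is a sum of gaps that
  vanish.  In the other case the vectors $d_a,\ldots,d_{b-1}$ do not
  change $x_{a'}-x_{b'}$.
\end{proof}

The maps $s_*$ do not satisfy the relations of an action of $F$, but
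their effect is recorded by a quasimorphism.  For a word
$s_1\cdots s_m$ in the chords, let $\phi_j$ be the composite of the
maps $(s_i)_*$ over the letters that lie in $F_j$, with the leftmost
letter applied first.

\begin{lem}[Quasimorphism]\label{lem:quasi}
  There is a function $q\colon F\to\R$ such that
  \[q(ff')=q(f)+q(f')+O(1),\qquad q(fw)=q(f)+1,\]
  and $q(s_1\cdots s_m)=\sum_j\kappa_j\phi_j(0)$ for every word in the
  chords.
\end{lem}

\begin{proof}
  Fix $j$ and puncture the strip $\R\times[-1,1]$ at the points $(i,0)$
  with $i\in\Z$.  Consider arcs that start on the bottom edge and end
  at a puncture or on the top edge, up to homotopies that let endpoints
  slide along the edges.  Lifting them to the universal cover, starting
  from a fixed lift of the bottom edge, orders them from left to right.
  Orientation-preserving homeomorphisms that preserve each edge
  preserve this order.  Let $\alpha_i$ be the straight arc from
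  $(i,-1)$ to $(i,0)$ and let $\beta_i$ be the straight arc from
  $(i+\frac12,-1)$ to $(i+\frac12,1)$.  Then
  $\alpha_i<\beta_i<\alpha_{i+1}$, and every arc lies between two of
  the $\alpha_i$.

  Join the punctures $a$ and $b$ by a path that passes below the
  punctures between them.  Let $\tau_{ab}$ be the product of the
  counterclockwise half twists along the translates of this path by
  $n_j\Z$, which are disjoint.  We let homeomorphisms act on the right.
  The $\tau_{a,a+1}$ satisfy the Artin relations of type
  $\wt A_{n_j-1}$.  By Definition~\ref{def:chords}(1) we get an action
  of $F_j$ on arcs in which $s_{a,a+1}$ acts as $\tau_{a,a+1}$ and
  $w_j$ acts as translation by $-1$.  When $a<b<c<a+n_j$, the twist
  $\tau_{bc}$ carries the path from $a$ to $b$ to the path from $a$ to
  $c$, so $\tau_{ac}=\tau_{bc}^{-1}\tau_{ab}\tau_{bc}$.  By
  Definition~\ref{def:chords}(2) and induction, every $s_{ab}$ acts as
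  $\tau_{ab}$.

  Let $J_i$ be the order interval $[\alpha_i,\beta_i]$.  The twist
  $\tau_{ab}$ sends $\alpha_a$ to $\alpha_b$ and fixes $\beta_b$, so it
  maps $J_i$ into $J_b$ for $a\leq i\leq b$.  For $i$ outside
  $[a,b]+n_j\Z$ it fixes $\alpha_i$ and $\beta_i$.  Thus
  $J_i\cdot s\subset J_{s_*(i)}$ for every chord $s$ in $F_j$.

  For $f\in F$ with component $f_j$, let $\nu_j(f)$ be the integer
  $\nu$ with $\alpha_\nu\leq\alpha_0\cdot f_j<\alpha_{\nu+1}$.  The
  action preserves order and commutes with translation by $n_j$, so
  $|\nu_j(ff')-\nu_j(f)-\nu_j(f')|\leq n_j$.  Moreover
  $\nu_j(fw)=\nu_j(f)-1$, and $\nu_j(s_1\cdots s_m)=\phi_j(0)$ by the
  previous paragraph.  The function
  $q=\sum_j\kappa_j\nu_j+(1+\sum_j\kappa_j)\,\omega_1$ has the required
  properties.
\end{proof}

\begin{prop}[Drift]\label{prop:drift}
  Let $u_0\in M$ and let $s_1,\ldots,s_m$ be chords.  Suppose that for
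  each $i$ the join $u_{i-1}\join s_i$ lies in $M$, where
  $u_i=s_i^{-1}(u_{i-1}\join s_i)$.  Then
  \[h(u_m)-h(u_0)=q(s_1\cdots s_m)+O(1),\]
  with an error that does not depend on $m$.
\end{prop}

\begin{proof}
  Start with $x\in Z(u_0)$ and apply Lemma~\ref{lem:transport} $m$
  times to obtain $x'\in Z(u_m)$.  The changes in $\eta$ telescope to
  \[\eta(x')-\eta(x)=\sum_j\kappa_j\sum_{i=1}^{n_j}g_i(x)\,(\phi_j(i)-i),\]
  where the inner sum uses the gaps in $E_j$.  Since $\phi_j$ is
  nondecreasing and commutes with the shift by $n_j$, each $\phi_j(i)-i$
  is within $n_j$ of $\phi_j(0)$.  The gaps of $x$ are nonnegative and
  sum to $1$, so the total is $\sum_j\kappa_j\phi_j(0)+O(1)$.
\end{proof}

\section{Annular coordinates}\label{sec:annular}

The group $G$ is generated by the finite set that consists of $P_0$ and
the elements of $M$ with height in $[0,1)$.  Let $d$ be the
corresponding word metric.  The generators are simple, so
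$d(x,x')\leq1$ implies $xw^{-1}\leq x'\leq xw$, and $\delta\leq d$.

\begin{defn}[Exits]
  For $y\notin F$, the \emph{exit} of $y$ is
  $e(y)=w\meet\pi(y)^{-1}y$.  It is nontrivial, so by the maximality of
  $\pi(y)$ it lies in $M$.  The \emph{annular coordinate}
  $\theta\colon G\to\R$ is defined by
  \[\theta(y)=h(e(y))-q(\pi(y))\ \text{ for }y\notin F,\qquad
    \theta(y)=-q(y)\ \text{ for }y\in F.\]
  The \emph{level} of $y\in G$ is $\Omega(y)=\omega_1(\pi(y))$.  When
  $y\notin F$ and $y\leq y'$, we say that $y$ \emph{survives} in $y'$
  if $\pi(y)e(y)\not\leq\pi(y')$.
\end{defn}

The level is order-preserving and $\Omega(yw)=\Omega(y)+1$.  We have
$\theta(yw)=\theta(y)$ for $y\notin F$ and $\theta(yw)=\theta(y)-1$ for
$y\in F$.  For all $y\in G$ and $f\in F$,
\begin{equation}\label{eq:equivariance}
  \theta(fy)=\theta(y)-q(f)+O(1),\qquad
  \Omega(fy)=\Omega(y)+\omega_1(f).
\end{equation}

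\begin{lem}[Survival]\label{lem:survival}
  If $y$ survives in $y'$, then $y'\notin F$, $\Omega(y')=\Omega(y)$
  and $\theta(y')=\theta(y)+O(1)$.  If $x\meet y\notin F$, then
  $x\meet y$ survives in $x$ or in $y$.
\end{lem}

\begin{proof}
  Let $z=\pi(y)$, $z'=\pi(y')$ and $u_0=e(y)$.  Write
  $z^{-1}z'=s_1\cdots s_m$ as a product of chords and factored
  translations, and let $z_i=zs_1\cdots s_i$.  We construct $u_i\in M$
  with $zu_0\leq z_iu_i\leq y'$.  Given $u_{i-1}$, let
  $v=u_{i-1}\join s_i$, so that $zu_0\leq z_{i-1}v\leq y'$.  If $v$ were
  in $P_0$, then $z_{i-1}v\leq z'$, contrary to survival.  So $v\in M$.
  Hence $s_i$ is in the bottom row and is a chord, and we set
  $u_i=s_i^{-1}v$.

  Since $z'u_m\leq y'$, we have $y'\notin F$ and $u_m\leq e(y')$.
  Since all the $s_i$ are chords, the levels agree.  By
  \eqref{eq:heights}, Proposition~\ref{prop:drift} and
  Lemma~\ref{lem:quasi},
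  \[h(e(y'))-h(e(y))=q(s_1\cdots s_m)+O(1)=q(z')-q(z)+O(1).\]
  This proves the first assertion.  For the second, let $p=x\meet y$.
  If $\pi(p)e(p)$ were below both $\pi(x)$ and $\pi(y)$, it would be
  below their meet $\pi(p)$.
\end{proof}

\begin{lem}[Adjacent points]\label{lem:adjacent}
  If $y,y'\notin F$ and $y\leq y'\leq yw$, then
  $\theta(y')=\theta(y)+O(1)$.  The same estimate holds for all
  $y,y'\in G$ with $d(y,y')\leq1$.
\end{lem}

\begin{proof}
  For the first assertion it suffices to show that $y$ survives in $y'$
  or that $y'$ survives in $yw$.  The element $s=\pi(y)^{-1}\pi(y')$
  lies in $P_0$.  If neither survives, then $e(y)\leq s$ and
  $e(y')\leq\partial s$.  The first inequality puts $s$ in the top row.
  Then $\partial s$ is in the bottom row and has no divisor in $M$, a
  contradiction.  The second assertion follows from the first when
  neither point is in $F$.  Otherwise it follows from
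  \eqref{eq:equivariance}, because the generating set is finite.
\end{proof}

\begin{defn}[Twisting about a sheet]
  For a sheet $c$ and $x,y\in G$, let
  \[d_c(x,y)=\sup_{g\in c}|\theta(g^{-1}x)-\theta(g^{-1}y)|.\]
  By \eqref{eq:equivariance}, any single $g\in c$ gives this supremum
  up to $O(1)$.  Thus $d_c$ is a pseudometric, and
  $d_{gc}(gx,gy)=d_c(x,y)$.  By Lemma~\ref{lem:adjacent},
  $d_c\leq O(1)\,d$.  For subsets $U$ and $U'$ of $G$, we write
  $d_c(U,U')$ for the supremum of $d_c$ on $U\times U'$.
\end{defn}

\begin{prop}[Bounded image]\label{prop:bgi}
  If the track from $x$ to $y$ misses the sheet $c$, then
  $d_c(x,y)=O(1)$.  In particular, $d_c(c',c')=O(1)$ for every sheet
  $c'\neq c$.
\end{prop}

\begin{proof}
  We may assume that $c=F$.  By Lemma~\ref{lem:survival}, each
  $p_t=xw^t\meet y$ survives in $xw^t$ or in $y$, so $\theta(p_t)$ is
  within $O(1)$ of $\theta(x)$ or of $\theta(y)$.  The sequence
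  $\theta(p_t)$ starts at $\theta(x)$, ends at $\theta(y)$, and has
  bounded steps by Lemma~\ref{lem:adjacent}.  So $\theta(x)$ and
  $\theta(y)$ are within $O(1)$ of each other.  The last assertion
  holds because a track between two points of $c'$ stays in $c'$.
\end{proof}

The times at which a track enters and leaves a sheet can change
drastically when an endpoint is moved by one step.  The next lemma
finds a time between them that is stable.

\begin{lem}[Stable times]\label{lem:time}
  There is a constant $K_0$ with the following property.  If
  $d_c(x,y)>K_0$ and $g\in c$, then the track from $x$ to $y$ lies in
  $c$ during a nonempty time interval $[a,b]$, and
  \[a-1\leq\Omega(g^{-1}y)-\Omega(g^{-1}x)\leq b+1.\]
  The middle term does not depend on $g$, and it changes by at most $2$
  when $x$ and $y$ are each moved by distance at most $1$.
\end{lem}

\begin{proof}
  The last sentence follows from the properties of $\Omega$, and the
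  track meets $c$ by Proposition~\ref{prop:bgi}.  We may assume that
  $g=1$.

  If $a=t_0$, then $xw^a\leq y$ gives $\Omega(x)+a\leq\Omega(y)$.
  Otherwise let $p=p_{a-1}$.  The track from $x$ to $p$ misses $F$, so
  $\theta(p)=\theta(x)+O(1)$.  For large $K_0$ this prevents $p$ from
  surviving in $y$.  So $p$ survives in $xw^{a-1}$, and
  $\Omega(x)+a-1=\Omega(p)\leq\Omega(y)$.

  If $b=t_1$, then $y\leq xw^b$ gives $\Omega(y)\leq\Omega(x)+b$.
  Otherwise let $p=p_{b+1}$.  Now $\theta(p)=\theta(y)+O(1)$, so $p$
  cannot survive in $xw^{b+1}$.  Hence $p$ survives in $y$, and
  $\Omega(y)=\Omega(p)\leq\Omega(x)+b+1$.
\end{proof}

\begin{lem}[Local finiteness]\label{lem:local}
  For each $R$ there is an $R'$ such that $d(z,z')\leq R'$ whenever
  $\delta(z,z')\leq1$ and $d_c(z,z')\leq R$ for every sheet $c$.
\end{lem}

\begin{proof}
  We may assume that $z=1$ and $z'=uw^m$ with $u\in P$.  If $u\in P_0$,
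  then $\theta(z')=-q(u)-m$, so $m$ is bounded.  If $u\in M$, then
  $\pi(u)\in P_0$ and $e(u)$ divides $u$, so
  $\theta(z')=\theta(u)=h(u)+O(1)$.  Thus $u$ lies in a finite set that
  depends only on $R$.  The sheet $uF$ now bounds
  $|\theta(w^m)-\theta(u^{-1})|$, and hence it bounds $m$.
\end{proof}

\part{Main Theorems}

We now combine the tools of Part II with the lattice structure of $G$.

\section{Proof of Theorem A: Semihyperbolic Garside groups}

We turn each track into a path with bounded steps by inserting powers
of $w$.  We then show that paths with nearby endpoints have nearby
images, and finally we find a parametrization that keeps them in step.
Two pairs $(x,y)$ and $(x',y')$ are \emph{neighbors} if $d(x,x')\leq1$
and $d(y,y')\leq1$.

\begin{defn}[Paths]\label{def:paths}
  Fix $x,y\in G$.  Let $c$ be a sheet that the track from $x$ to $y$
  occupies during the time interval $[a,b]$.  Choose $g\in c$ and write
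  $\theta_c(z)=\theta(g^{-1}z)$.  For $t\in[a,b]$ we have
  $\theta_c(p_tw^m)=\theta_c(p_t)-m$.  Let $x_t$ and $y_t$ be points of
  $p_t\gen w$ at which $\theta_c$ is closest to $\theta_c(x)$ and to
  $\theta_c(y)$, respectively.  Let $t_c$ be the integer in $[a,b]$
  closest to $\Omega(g^{-1}y)-\Omega(g^{-1}x)$.  Form the sequence
  \[x_a,\ \ldots,\ x_{t_c},\ x_{t_c}w^{\epsilon},\ x_{t_c}w^{2\epsilon},\
    \ldots,\ y_{t_c},\ \ldots,\ y_b,\]
  where $\epsilon=\pm1$.  The portion from $x_{t_c}$ to $y_{t_c}$ is
  the \emph{twist} in $c$.  Concatenating these sequences over the
  sheets met by the track gives the \emph{path} $\Gamma(x,y)$.  It
  begins at $x$ and ends at $y$.  A vertex in $p_t\gen w$ has time $t$,
  and a step that increases the time is an \emph{advance}.  We make the
  choices for $x=1$ and translate, so that $\Gamma$ is equivariant.
\end{defn}

\begin{lem}[Position]\label{lem:position}
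  Let $z$ be a vertex of $\Gamma(x,y)$ and let $c$ be a sheet.
  \begin{enumerate}
  \item If the track misses $c$, or if $z$ comes no later than the
    start of the twist in $c$, then $d_c(x,z)=O(1)$.
  \item If the track misses $c$, or if $z$ comes no earlier than the
    end of the twist in $c$, then $d_c(z,y)=O(1)$.
  \item If $z$ is reached after $m$ steps of the twist in $c$, then
    $d_c(x,z)=m+O(1)$.
  \end{enumerate}
  Consecutive vertices are at distance $O(1)$.  Moreover,
  Lemma~\ref{lem:local} remains true with the hypothesis
  $\delta(z,z')\leq R$ in place of $\delta(z,z')\leq1$.
\end{lem}

\begin{proof}
  When $z\in c$, items (1)--(3) hold by construction.  When
  $z\notin c$, the relevant initial or final segment of the track
  misses $c$ and Proposition~\ref{prop:bgi} applies.  The endpoints
  $z,z'$ of an advance satisfy $\delta(z,z')=1$, and for each sheet
  they are both covered by (1) or both by (2).  So $d(z,z')=O(1)$ by
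  Lemma~\ref{lem:local}.  For the last assertion, the path
  $\Gamma(z,z')$ has at most $R$ advances and at most $R+1$ twists,
  each of length at most $R+1$.
\end{proof}

\begin{lem}[Order]\label{lem:order}
  After increasing $K_0$, the following holds.  If $(x,y)$ and
  $(x',y')$ are neighbors, then the sheets $c$ with $d_c(x,y)>K_0$ are
  met by both tracks, in the same order, and their times $t_c$ on the
  two paths differ by $O(1)$.
\end{lem}

\begin{proof}
  Since $d_c(x',y')=d_c(x,y)+O(1)$, Lemma~\ref{lem:time} shows that
  both tracks meet $c$ and gives the assertion about times.  If another
  sheet $c'$ came after $c$ on the first track and before $c$ on the
  second, then Lemma~\ref{lem:position} and Proposition~\ref{prop:bgi}
  would give $d_c(c',y)=O(1)$ and $d_c(x',c')=O(1)$.  This would imply
  $d_c(x,y)=O(1)$.
\end{proof}

\begin{lem}[Nearby images]\label{lem:nearby}
  If $(x,y)$ and $(x',y')$ are neighbors, then every vertex $z$ of
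  $\Gamma(x,y)$ is within distance $O(1)$ of a vertex $z'$ of
  $\Gamma(x',y')$.
\end{lem}

\begin{proof}
  Call a sheet \emph{large} if $d_c(x,y)>K_0$.  If $z$ lies on the twist
  in a large sheet $c$, choose $z'$ on the corresponding twist of
  $\Gamma(x',y')$ with $d_c(z,z')=O(1)$.  This is possible by
  Lemma~\ref{lem:position}(3).  Otherwise $z$ lies in one of the
  stretches into which the twists in large sheets cut the path.  Choose
  $z'$ in the corresponding stretch of $\Gamma(x',y')$, endpoints
  included, with time as close as possible to that of $z$.

  In both cases, Lemma~\ref{lem:order} and
  Definition~\ref{def:track}(3) show that the times of $z$ and $z'$
  differ by $O(1)$, and hence $\delta(z,z')=O(1)$.  For each large sheet
  $c$ not already considered, $z$ and $z'$ lie on the same side of the
  twist in $c$, so $d_c(z,z')=O(1)$.  For a sheet that is not large,
  every vertex of either path is within $O(1)$ of $x$ in the
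  pseudometric $d_c$.  The last assertion of Lemma~\ref{lem:position}
  now bounds $d(z,z')$.
\end{proof}

The lengths of corresponding twists on neighboring paths differ by
$O(1)$, but these errors could accumulate along the path.  So we do not
parametrize by length.  Instead we measure each twist against other
sheets, which do not move when the endpoints do.

\begin{defn}[Total twisting]\label{def:total}
  A \emph{chain} for $(x,y)$ is a possibly empty list $c_1,\ldots,c_m$
  of distinct sheets met by the track from $x$ to $y$, in the order in
  which they are met.  Put $c_0=\{x\}$ and $c_{m+1}=\{y\}$.  By
  Lemma~\ref{lem:position} and Proposition~\ref{prop:bgi} there is a
  constant $B_1$ such that
  \begin{equation}\label{eq:chain}
    |d_{c_i}(c_{i-1},c_{i+1})-d_{c_i}(x,y)|\leq B_1
  \end{equation}
  for all chains.  Fix a constant $K>K_0+5B_1$ so large that $K-5B_1$
  also exceeds the bound in Lemma~\ref{lem:position}(1).  The
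  \emph{value} of a chain is
  $\sum_{i=1}^m(d_{c_i}(c_{i-1},c_{i+1})-K)$, and $S(x,y)$ is the
  largest value of a chain for $(x,y)$.
\end{defn}

By \eqref{eq:chain}, inserting a sheet $c$ into a chain increases the
value by $d_c(x,y)-K$, up to an error of at most $5B_1$.  So every
sheet in an optimal chain has $d_c(x,y)\geq K-5B_1$.

\begin{lem}[Total twisting]\label{lem:total}
  If $(x,y)$ and $(x',y')$ are neighbors, then $S(x',y')=S(x,y)+O(1)$.
  If the twist of $\Gamma(x,y)$ in $c$ starts at $z_0$ and reaches $z$
  after $m$ steps, then $S(x,z)=S(x,z_0)+m+O(1)$.
\end{lem}

\begin{proof}
  By Lemma~\ref{lem:order}, an optimal chain for $(x,y)$ is also a
  chain for $(x',y')$.  Only the first and last terms of its value
  change, and they change by $O(1)$.  The first assertion follows by
  symmetry.

  The pairs $(x,z_0)$ and $(x,z)$ have the same chains, and $c$ is the
  last sheet on both tracks.  Replacing $z_0$ by $z$ affects only the
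  last term of a value.  If the chain does not contain $c$, this term
  changes by $O(1)$ by Proposition~\ref{prop:bgi}.  If it does, this
  term increases by $m+O(1)$.  So $S(x,z)\leq S(x,z_0)+m+O(1)$.  An
  optimal chain for $(x,z_0)$ does not contain $c$, by the choice of
  $K$, and appending $c$ to it gives the reverse inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:garside}]
  Let $T(x,z)=S(x,z)+\Lambda\,\delta(x,z)$ for a constant $\Lambda$ to
  be chosen.  This function is $G$-invariant, $T(x,x)=0$, and it is
  Lipschitz in both variables by Lemma~\ref{lem:total}.

  Let $z_0,z_1,\ldots$ be the vertices of $\Gamma(x,y)$.  An advance
  increases $\delta(x,\cdot)$ by $1$ and decreases $S(x,\cdot)$ by at
  most some constant $C_1$.  Along $m$ consecutive steps of a twist,
  $\delta(x,\cdot)$ is constant and $S(x,\cdot)$ increases by at least
  $m-C_2$ for some constant $C_2$.  Distinct twists are separated by an
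  advance.  With $\Lambda=C_1+C_2+1$ we therefore have
  \[T(x,z_j)-T(x,z_i)\geq j-i-C_2\qquad\text{for }i<j.\]
  Since $T$ is Lipschitz and the steps are bounded, the three
  quantities $|i-j|$, $d(z_i,z_j)$ and $|T(x,z_i)-T(x,z_j)|$ are
  comparable up to uniform multiplicative and additive constants.

  Let $\gamma_{x,y}(0)=x$.  For $1\leq m<T(x,y)$, let $\gamma_{x,y}(m)$
  be the first vertex $z$ of $\Gamma(x,y)$ with $T(x,z)\geq m$.  For
  all larger $m$ let $\gamma_{x,y}(m)=y$.  Then
  \begin{equation}\label{eq:clock}
    T(x,\gamma_{x,y}(m))=\min\{m,T(x,y)\}+O(1),
  \end{equation}
  so these sequences are uniform quasigeodesics.  They are equivariant
  by construction.

  Finally, let $(x',y')$ be a neighbor of $(x,y)$ and let
  $z=\gamma_{x,y}(m)$.  Let $z'$ be the nearby vertex of
  $\Gamma(x',y')$ given by Lemma~\ref{lem:nearby}.  By \eqref{eq:clock}
  and the Lipschitz property,
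  \[T(x',z')=\min\{m,T(x',y')\}+O(1)=T(x',\gamma_{x',y'}(m))+O(1).\]
  Both $z'$ and $\gamma_{x',y'}(m)$ are vertices of $\Gamma(x',y')$, so
  they are at distance $O(1)$.  Hence $d(z,\gamma_{x',y'}(m))=O(1)$.
\end{proof}

\section{Proof of Theorem B: Semihyperbolic Artin groups}

A track between two points of $A$ can stray far from $A$.  We project
it back to $A$ and show that the projection loses at most half of its
progress.

\begin{defn}[Projection]
  The homomorphism $\omega_j-\omega_1$ vanishes on $D$, so it extends
  to a homomorphism $\chi_j\colon G=A*_DF\to\Z$ that vanishes on $A$.
  For $z$ in the set $AF$, let
  \[\bar z=z\prod_jw_j^{-\chi_j(z)}\quad\text{and}\quad
    r(z)=\max_j\chi_j(z)-\min_j\chi_j(z).\]
  If $z=af$, then $\bar z\in aD\subset A$.  The map $z\mapsto\bar z$ is
  $A$-equivariant, fixes $A$ pointwise and commutes with right
  multiplication by $w$.  The number $r(z)$ vanishes on $A$, depends
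  only on $z\gen w$, and changes by at most $1$ along each letter of a
  track.
\end{defn}

\begin{lem}[Changing sheets]\label{lem:change}
  A track between two points of $AF$ stays in $AF$.  If two consecutive
  points on it lie in different sheets, then both lie in $A$.
\end{lem}

\begin{proof}
  Let $c_1,\ldots,c_m$ be the sheets met by the track.  They are
  distinct by Lemma~\ref{lem:sheets}, and we may assume that $m\geq2$.
  The letter that leads from $c_i$ to $c_{i+1}$ lies in $M\subset A$,
  so its endpoints lie in a single coset $A_i$ of $A$.  Thus
  $c_1,A_1,c_2,\ldots,A_{m-1},c_m$ is a walk in the Bass--Serre tree of
  $A*_DF$.  Deleting each $c_{i+1}$ for which $A_i=A_{i+1}$, and merging
  these two vertices, leaves a walk with no backtracking.  It must be
  the geodesic $c_1,A,c_m$, so every $A_i$ equals $A$.
\end{proof}

\begin{lem}[Distances]\label{lem:distances}
  For $z,z'\in AF$ we have
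  \[|d(\bar z,\bar z')-d(z,z')|\leq O(1)\,(\delta(z,z')+1).\]
\end{lem}

\begin{proof}
  If $z$ and $z'$ lie in different sheets, then the track between them
  passes through $A$.  So $r(z)$ and $r(z')$ are at most
  $\delta(z,z')$, and this bounds $d(z,\bar z)$ and $d(z',\bar z')$.

  Otherwise $f=z^{-1}z'\in F$ and
  $\bar z^{-1}\bar z'=(\zeta^{-1}f\zeta)\prod_jw_j^{-\chi_j(f)}$, where
  $\zeta$ is a product of powers of the $w_j$.  Since each $w_j^{n_j}$
  is central in $F$, we may replace $\zeta$ by an element of a fixed
  finite set.  It remains to note that $|\chi_j(f)|\leq\delta(z,z')$.
\end{proof}

\begin{lem}[Progress]\label{lem:progress}
  If $z=p_s$ and $z'=p_t$ lie on the track between two points $x,y$ of
  $A$ and $s<t$, then $\delta(\bar z,\bar z')\geq(t-s)/2$.
\end{lem}

\begin{proof}
  The first and last points of the track in the sheet of $z$ lie in $A$
  by Lemma~\ref{lem:change}.  After translating by an element of $A$
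  and shifting time, we may assume that this sheet is $F$, that the
  track occupies it during $[0,b]$, and that $p_0=1$.  Write
  $\pi(y)=y_1\cdots y_k$ with $y_j\in F_j^+$.  For $0\leq i\leq b$ we
  have $p_i=\prod_j(w_j^i\meet y_j)$.  So the $F_j$-components of the
  first $b$ letters spell the beginning of the normal form of $y_j$.
  They consist of some copies of $w_j$, then some \emph{proper}
  letters, different from $1$ and $w_j$, and then some copies of $1$.

  \smallskip\emph{Case 1: $t\leq b$.}  All winding numbers of
  $p_b\in D$ are equal, say to $m$.  Hence in each factor the copies of
  $w_j$ occupy positions at most $m$ and the copies of $1$ occupy
  positions greater than $m$.  The first letter of the track is not
  $w$, so some factor has no copies of $w_j$, and its letters in
  positions $1,\ldots,m$ are proper.  The letter in position $b$ is not
  $1$, so some factor has no copies of $1$, and its letters in
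  positions $m+1,\ldots,b$ are proper.  Therefore some component of
  $z^{-1}z'$ has at least $(t-s)/2$ proper letters in its normal form.
  This number is unchanged by multiplying on either side by powers of
  $w_j$, and so it is a lower bound for $\delta(\bar z,\bar z')$.

  \smallskip\emph{Case 2: $t>b$.}  Let $r=r(z)$ and $r'=r(z')$.  The
  track passes through $A$ between $z$ and $z'$, so $r+r'\leq t-s$.
  Let
  \[\hat z=z\prod_jw_j^{\max_l\chi_l(z)-\chi_j(z)}\in\bar z\gen w,\]
  and define $\hat z'$ similarly.  Then $z\leq\hat z\leq zw^r$ and
  $z'\leq\hat z'\leq z'w^{r'}$.

  We claim that $\hat zw^i\leq z'$ implies $i\leq-r$.  This is clear
  when $r=0$, since no letter of the track is $w$.  When $r>0$, choose
  $j$ with $\omega_j(z)$ minimal and let $z_j=w_j^s\meet y_j$ be the
  corresponding component of $z$.  Then $\omega_j(z)<s$, so
  $z_j\neq w_j^s$.  Thus the copies of $w_j$ in the normal form of
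  $y_j$ are exhausted, and $z_jw_j\not\leq y_j$.  But
  $\hat zw^i\leq z'\leq y$ gives $\hat zw^i\leq\pi(y)$, whose
  $F_j$-component reads $z_jw_j^{r+i}\leq y_j$.  This proves the claim.

  Now suppose that $\hat zw^i\leq\hat z'\leq\hat zw^{i'}$.  The first
  inequality gives $\hat zw^{i-r'}\leq z'$, so $i\leq r'-r$.  The second
  gives $z'\leq zw^{r+i'}$, so $i'\geq t-s-r$.  Hence
  $\delta(\bar z,\bar z')\geq t-s-r'$.  Applying this to the reversed
  track, by Definition~\ref{def:track}(2), gives
  $\delta(\bar z,\bar z')\geq t-s-r$ as well.  One of $r$ and $r'$ is
  at most $(t-s)/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:semi}]
  Let $d_A$ be a word metric on $A$.  Then $d\leq O(1)\,d_A$ on $A$.
  Since $d$-balls are finite, a bound on $d$ implies a bound on $d_A$.

  For $x,y\in A$, the sequence $\gamma_{x,y}$ lies in $AF$ by
  Lemma~\ref{lem:change}.  Its projection $\bar\gamma_{x,y}$ runs from
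  $x$ to $y$ in $A$, and these sequences are $A$-equivariant.  By
  Lemma~\ref{lem:distances}, projection takes pairs at bounded distance
  to pairs at bounded distance.  So $\bar\gamma_{x,y}$ has bounded
  steps in $d_A$, and $d_A(\bar\gamma_{x,y}(m),\bar\gamma_{x',y'}(m))$
  is bounded when $d_A(x,x')$ and $d_A(y,y')$ are at most $1$.  For any
  two points $z,z'$ of $\gamma_{x,y}$, Lemmas~\ref{lem:distances}
  and~\ref{lem:progress} give
  \begin{align*}
    d(z,z')&\leq d(\bar z,\bar z')+O(1)\,(2\delta(\bar z,\bar z')+1)\\
           &\leq O(1)\,(d_A(\bar z,\bar z')+1).
  \end{align*}
  Thus the $\bar\gamma_{x,y}$ are uniform quasigeodesics in $A$, and
  $A$ is semihyperbolic.  Finally, $\bar\gamma_{x,y}$ has at most
  $O(1)(d(x,y)+1)$ steps, so $A$ is undistorted in $G$.
\end{proof}

\section{Proof of Theorem C: Finite-type quotients}

This section uses only Theorem~\ref{thm:ms} and the heights of
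Definition~\ref{def:height}.  Let $N>4B$ be a common multiple of
$n_1,\ldots,n_k$ and let $\psi$ be conjugation by $w^N$.  This
automorphism fixes $P_0$ pointwise and adds $N$ to the height of every
element of $M$.  So the set $P_N$ of $\psi$-orbits in $P$ is finite.  We
write $[u]$ for the orbit of $u$.

We use a standard recognition criterion; see \cite{Bes06} and
\cite[Chapter VI]{DDGKM}.  Let $Q$ be a finite set with a partially
defined product that has a unit and an additive length, positive away
from the unit.  Suppose that the product is cancellative on both sides,
and associative in the sense that $(uv)z$ is defined exactly when
$u(vz)$ is, with the same value.  Suppose also that $Q$ is a lattice
under both left and right divisibility, with the same maximum.  Then
the group presented by $Q$ and its product is a Garside group whose set
of simple elements is $Q$.

\begin{lem}[Finite lattices]\label{lem:germ}
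  The group $G_N$ is a Garside group with simple elements $P_N$.
\end{lem}

\begin{proof}
  Define $[u][v]=[uv]$ whenever the representatives can be chosen with
  $uv\in P$.  To see that this is well defined, suppose that $uv$ and
  $u\psi^i(v)$ both lie in $P$.  If $u$ or $v$ is in $P_0$, the two
  products lie in the same orbit.  If both are in $M$, then $v$ and
  $\psi^i(v)$ both divide $\partial u\in M$, so $i=0$ by
  \eqref{eq:heights}.  The unit, the length and associativity descend
  from $P$.

  For left cancellation, suppose that $uv'=\psi^i(uv)$ with
  $uv\in P$.  If $u\in P_0$ then $v'=\psi^i(v)$, and if $uv\in P_0$
  then $v'=v$.  Otherwise $uv$ and $\psi^i(uv)$ are elements of $M$
  above $u\in M$, so $i=0$.  Right cancellation is similar.

  Left and right divisibility agree on $P_N$: we have $[u]\leq[z]$
  exactly when $u\leq\psi^i(z)$ for some $i$.  The minimum is $[1]$ and
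  the maximum is $[w]$, so it suffices to find the join of two orbits.
  Choose representatives $u$ and $v$, with $u\join v\in M$ if this is
  possible.  Any upper bound has a representative $z$ with $z\geq u$
  and $z\geq\psi^i(v)$ for some $i$.  We claim that $[z]\geq[u\join v]$.
  This is clear if one of $u$, $v$ and $z$ is fixed by $\psi$.  If all
  three lie in $M$, then $u\join\psi^i(v)$ lies between two elements of
  $M$ and so belongs to $M$.  By our choice, $u\join v\in M$ too.  Then
  $h(v)$ and $h(\psi^i(v))$ are both within $2B$ of $h(u)$, so $i=0$.
  Thus $[u\join v]$ is the join.

  The group presented by $P_N$ is obtained from $G$ by imposing
  $\psi(u)=u$ for all $u\in P$, so it is $G_N$.
\end{proof}

\begin{lem}[Free kernel]\label{lem:free}
  The kernel of $G\to G_N$ is free.
\end{lem}

\begin{proof}
  Consider the $\Delta$-complex with one vertex and with a $d$-simplex
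  for each sequence of $d$ nontrivial elements of $P$ whose product is
  in $P$.  Its fundamental group is $G$.  Let $Y$ be the cover that
  corresponds to the kernel.  The vertex set of $Y$ is $G_N$, and the
  vertices of each simplex form a strictly increasing chain in $G_N$.

  We exhaust $Y$ by the full subcomplexes on intervals $[a,b]$ of
  $G_N$, starting from a single vertex and alternately raising $b$ and
  lowering $a$.  To pass from $[a,b]$ to $[a,b']$, add the new vertices
  one at a time in order of increasing length.  When a vertex $g$ is
  added, no vertex above it is present, and the vertices below it that
  are present are exactly those in $[a,g]$.  So adding $g$ attaches a
  cone on the order complex of the poset
  \[L=\{u\in P\setminus\{1\} : [u]\leq[z]\}
     =\bigcup_{i\in\Z}\,(1,\psi^i(z)],\]
  where $[z]\neq[1]$ is the greatest simple right divisor of $a^{-1}g$.

  If $z\in P_0$, then $L$ has a maximum and is contractible.  Suppose
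  that $z\in M$.  Every chain in $L$ lies in one of the contractible
  posets $(1,\psi^i(z)]$.  By \eqref{eq:heights}, any two of these
  posets intersect in $(1,z]\cap P_0$.  This set is either empty or has
  a maximum, since $P_0$ is a sublattice.  So $L$ is either contractible
  or a disjoint union of contractible components.

  In every case, adding $g$ has the effect, up to homotopy, of wedging
  on a possibly empty set of circles.  Lowering $a$ is symmetric.  Hence
  $\pi_1(Y)$ is an increasing union of free groups, each a free factor
  of the next, and so it is free.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:quotient}]
  Only the last assertion remains.  Let $w^mu_1\cdots u_r$ be the normal
  form of a nontrivial element of $G$.  Take $N$ larger than
  $2B+|h(\partial u_i)-h(u_{i+1})|$ whenever both heights are defined.
  By \eqref{eq:heights}, a common lower bound of $[\partial u_i]$ and
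  $[u_{i+1}]$ then lifts to a common lower bound of $\partial u_i$ and
  $u_{i+1}$, so it is trivial.  Thus $[w]^m[u_1]\cdots[u_r]$ is a normal
  form in $G_N$, and the element has nontrivial image.
\end{proof}

\section{Proof of Theorem D: Euclidean Artin groups}

By the Farrell--Jones conjecture we mean its $K$- and $L$-theoretic
forms with coefficients in additive categories.  We need three known
facts about it.
\begin{enumerate}
\item It holds for Garside groups of finite type \cite{HO21}.
\item It holds for every group that has a finite series of normal
  subgroups with free quotients, of any rank \cite{BKW21}.
\item It passes to subgroups.  It also holds for a group that maps onto
  a group $Q$, provided that it holds for $Q$ and for the preimage of
  each virtually cyclic subgroup of $Q$; see \cite{Luck25}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{main:artin}]
  Everything except the Farrell--Jones conjecture follows from
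  Theorems~\ref{main:semi} and~\ref{thm:consequences}.  Choose $N$ as in
  Theorem~\ref{main:quotient}.  The conjecture holds for $G_N$ by (1).
  Since $G_N$ is torsion-free, its virtually cyclic subgroups are
  trivial or infinite cyclic.  Their preimages in $G$ are free or
  free-by-cyclic, and so they satisfy the conjecture by (2).  By (3) it
  holds for $G$ and for its subgroup $A$.
\end{proof}

\begin{rem}[Sharpness]
  For $n\geq2$, a chord and a suitable power of $w$ generate a copy of
  $\Z^2$ in $A$.  So $A$ is not hyperbolic and its Dehn function is
  exactly quadratic.
\end{rem}

We close with the natural strengthening of Theorem~\ref{main:semi},
which our argument does not reach.

\begin{conj}[Biautomaticity]\label{conj:biautomatic}
  Every Artin group of euclidean type is biautomatic.
\end{conj}

A proof along the present lines would have to make the paths
$\gamma_{x,y}$ into a regular language.  The main difficulty is the
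function $S$ of Definition~\ref{def:total}.  Its terms
$d_c(c',c'')$ are suprema over entire sheets.  They can be read from a
track up to a bounded error, but we do not know how to compute them, or
any other stable substitute for them, exactly with a finite automaton.

\end{document}
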